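\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\newcommand{\Qbar}{{\overline{\mathbb Q}}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[A sharp dynamical Bogomolov inequality]{A sharp dynamical Bogomolov inequality for curves in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an endomorphism of $\bP^N$ over $\Qbar$ with no totally invariant subvariety. We prove that, unless $f$ is a Latt\`es map or preserves a fibration on a finite cover, a curve $C$ of genus $g$ has canonical height at least $c\deg C/(\deg C+g)$, provided that its orbit does not fall into a fixed invariant proper subset. The bound is optimal up to the constant $c$.
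\end{abstract}

\maketitle

\section{Introduction}

For curves, the theorem of Ullmo \cite{Ul} and Zhang \cite{Zh98} on Bogomolov's conjecture reads as follows.

\begin{thm}
Let $C$ be an irreducible curve in an abelian variety over $\Qbar$. Unless $C$ is a torsion translate of an elliptic curve, there is an $\epsilon>0$ such that only finitely many points of $C(\Qbar)$ have N\'eron--Tate height at most $\epsilon$.
\end{thm}

Zhang \cite{Zh95} asked for an analogue for the canonical height of a polarized endomorphism, with preperiodic subvarieties as the exceptions. Ghioca and Tucker \cite{GT}, extending work of Baker and Hsia, proved it for lines under coordinatewise polynomial maps. Abelian varieties and their quotients give further exceptions \cite{GTZ}. The problem has been solved for coordinatewise maps of $(\bP^1)^m$ \cite{GNY,MSW}, recently with uniform bounds \cite{DM,JY}. Beyond products, there are Manin--Mumford theorems for polynomial maps of the plane under a condition at infinity \cite{DFR}, and for subvarieties of bounded degree under general polynomial maps \cite{GaT}.

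In this paper we treat curves under endomorphisms of $\bP^N$, for every $N\ge2$, and we determine how small their heights can be. Let $f:\bP^N\to\bP^N$ be an endomorphism of degree $d\ge2$ over $\Qbar$. We say that $f$ is
\begin{itemize}
\item \emph{unexceptional} if no nonempty proper Zariski closed set $Z$ satisfies $f^{-1}(Z)=Z$;
\item \emph{Latt\`es} if it is postcritically finite and lifts to an abelian variety $A$ through a finite surjective morphism $A\to\bP^N$;
\item \emph{fibered} if there are $r\ge1$, a polarized endomorphism $f_B$ of a variety $B$ with $0<\dim B<N$, and an irreducible subvariety $\Gamma\subset\bP^N\times B$, invariant under $f^r\times f_B$, which maps onto both factors and is finite over $\bP^N$.
\end{itemize}
For an irreducible curve $C$ we write $g(C)$ for its geometric genus and $\hh_f(C)$ for its normalized canonical height (see Section~\ref{pre}). For any $\epsilon<\hh_f(C)$, only finitely many points of $C$ have canonical height at most $\epsilon$.

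\begin{thm}\label{main}
Let $f$ be unexceptional, and neither Latt\`es nor fibered. Then there are $c>0$ and a proper Zariski closed set $Y=f(Y)$ such that
\begin{equation}\label{ineq}
\hh_f(C)\ \ge\ c\,\frac{\deg C}{\deg C+g(C)}
\end{equation}
for every irreducible curve $C\subset\bP^N_{\Qbar}$ no iterate of which lies in $Y$.
\end{thm}

For such $f$, a curve with infinitely many preperiodic points, or with an infinite sequence of points whose heights tend to $0$, is therefore eventually mapped into $Y$. Moreover, all periodic curves, of all degrees, lie in $Y$. If $f$ has no periodic subvariety of intermediate dimension, then \eqref{ineq} holds for every curve. The last two hypotheses of the theorem can be checked on the critical locus.

\begin{cor}\label{cor}
Suppose that $f$ is unexceptional and that no component of its critical hypersurface is preperiodic; this holds on a dense Zariski open set of endomorphisms of degree $d$. Then the conclusion of Theorem~\ref{main} holds. In particular, there is one $\epsilon>0$ such that
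$$\{x\in C(\Qbar)\mid \hh_f(x)\le\epsilon\}$$
is finite for every line $C$, and every rational curve $C$ of any degree, no iterate of which lies in $Y$.
\end{cor}

Lower bounds for heights of subvarieties are usually given in terms of degrees, as in the work of Amoroso and David \cite{AD} on tori. The closest work relating small height to large genus is that of Ji and Xie \cite{JX}, who use woven currents to study small multisections of families of maps over a curve. We also use woven currents, following ideas of Bedford--Lyubich--Smillie \cite{BLS}, Dinh \cite{Dinh} and Dujardin \cite{Du05}.

The proof goes as follows. Curves violating \eqref{ineq} converge, after iteration, to an invariant measured family of entire curves (Section~\ref{leaves}). An inequality between arithmetic volumes shows that this family is dominated by a power of the Green current (Section~\ref{dom}). Solving Monge--Amp\`ere equations, we deduce that its tangent directions are invariant under every inverse branch of $f$ (Section~\ref{inv}). Its orders of contact with hypersurfaces then define a parabolic orbifold, and $f$ is Latt\`es (Section~\ref{proof}).

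\section{Preliminaries}\label{pre}

\noindent{\bf Heights.}
Fix a totally imaginary number field $K\subset\C$ over which $f$ is defined. Let $\overline L$ be $\mathcal O(1)$ with its canonical adelic metric \cite{Zh95}, whose height function is $\hh_f=\lim d^{-n}h\circ f^n$. For a curve $C$, put $\hh_f(C)=(\overline L^2\cdot C)/(2\deg C)$. We have $\overline L^{N+1}=0$ and $\hh_f(f(C))=d\,\hh_f(C)$. By Zhang's inequalities, the essential minimum of $\hh_f$ on $C$ lies between $\hh_f(C)$ and $2\hh_f(C)$.

Let $\overline M$ be $\mathcal O(1)$ with a nef adelic metric, on an integral $K$-subvariety of dimension $n$. Let $V^t_m$ be the span of the sections of $\mathcal O(m)$ with norms at most $e^{-tm}$ at the infinite places and at most $1$ at the finite ones. By the arithmetic Hilbert--Samuel formula and Boucksom--Chen \cite{BC},
\begin{equation}\label{bc}
\overline M^{n+1}=(n+1)\int_0^{e}\vol(V^t_\bullet)\,dt .
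\end{equation}
Here $e$ is at most the essential minimum of $\overline M$, and $V^t_\bullet$ contains an ample series for $t<e$. For such $t$, its volume is the limit of $m^{-n}$ times the moving self-intersection of $V^t_m$ \cite{LM}.

\medskip
\noindent{\bf Currents.}
We refer to \cite{GZ} for pluripotential theory and to \cite{DS10} for dynamics. Let $\omega$ be the Fubini--Study form of mass one and $\omega_j=d^{-j}f^{j*}\omega$. The Green current is
$$T=\omega+dd^cG=\omega_j+dd^c(d^{-j}G\circ f^j),$$
with $G$ H\"older continuous. A function $u$ is \emph{$T$-psh} if $G+u$ is $\omega$-psh, and we then write $T_u=T+dd^cu\ge0$. The measure $\mu=T^N$ is mixing, charges no pluripolar set, and satisfies $f^*\mu=d^N\mu$. Galois orbits of generic points whose heights tend to $0$ equidistribute to $\mu$ \cite{Yu}. We also use the following facts.

\begin{itemize}
\item[(P1)] For each $\epsilon>0$ there is a ball $U$ with $\mu(U)>0$ such that, for every $j$, at least $(1-\epsilon)d^{Nj}$ inverse branches of $f^j$ are defined on $2U$, with images whose diameters tend uniformly to $0$ (Briend--Duval; see \cite[\S1.4]{DS10}).
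\item[(P2)] A family of psh functions that is bounded in $L^1_{\rm loc}$ is bounded in $L^2_{\rm loc}(\omega\wedge T^{N-1})$ \cite{DNS}.
\item[(P3)] If $f$ is unexceptional, then $d^{-j}f^{j*}[V]\to(\deg V)T$ for every hypersurface $V$ \cite[Theorem 1.1]{DS08}.
\item[(P4)] For $n>0$ and $\psi$ continuous, there is a $T$-psh function $u$ with $T_u^N=e^{n(u-\psi)}\mu$ \cite[Theorem 4.23]{DDL}. By the comparison principle, $\min\psi\le u\le\max\psi$. By Dinew's inequality \cite{Di}, $T_u\wedge T^{N-1}\ge e^{n(u-\psi)/N}\mu$.
\end{itemize}

\begin{remark}
The inequality \eqref{ineq} is optimal for every $f$. Let $\ell$ be a line cut out by sufficiently general linear forms whose coefficients are roots of unity. By Bertini's theorem, $C=f^{-j}(\ell)$ is smooth, irreducible and a complete intersection. It has $g(C)/\deg C\asymp d^j$ and $\hh_f(C)=O(d^{-j})$. Exceptions like ours are also needed: the symmetric powers of a rational map of $\bP^1$ have a Zariski dense set of periodic lines.
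\end{remark}

\section{Limits of small curves}\label{leaves}

From now until the proof of Corollary~\ref{cor}, we assume that $f$ is unexceptional and not fibered, and that the conclusion of Theorem~\ref{main} fails. We will show that $f$ is Latt\`es.

There are countably many proper closed sets $Y=f(Y)$ over $K$. Choose curves $C_i$, never mapped into the first $i$ of them, with
$$\hh_f(C_i)\bigl(1+g(C_i)/\deg C_i\bigr)\to0 .$$
Let $m_i$ be least with $d^{m_i}\ge1+g(C_i)/\deg C_i$, and let $\ell_i\to\infty$ so slowly that $d^{m_i+\ell_i}\hh_f(C_i)\to0$. Consider the maps $\gamma:C\to\bP^N$ obtained by applying $f^j$, for $m_i\le j<m_i+\ell_i$, to the normalization of a conjugate of $C_i$ over $K$. Write $D=\deg\gamma^*\mathcal O(1)$. Then $g(C)\le D$, and $\hh_f(\gamma(C))\to0$ uniformly as $i\to\infty$.

Let $\E$ denote the limit, along a fixed nonprincipal ultrafilter on the indices $i$, of the average over these maps. It is invariant under $\gamma\mapsto f\circ\gamma$. Put
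$$S=\E\,D^{-1}\gamma_*[C].$$
This is a positive closed current of bidimension $(1,1)$ and mass one.

\begin{lemma}\label{generic}
Each proper subvariety contains $\gamma(C)$ with $\E$-probability zero, and $T\wedge S=\mu$.
\end{lemma}

\begin{proof}
Suppose that some proper subvariety contains $\gamma(C)$ with positive probability, and take an irreducible one $W$ of least dimension. We may take it over $\Qbar$. Each $f^j(W)$ has at least the same probability, and intersections of distinct ones have probability zero. Hence $W$ is preperiodic, contrary to the choice of the $C_i$.

Let $H$ be a general hyperplane whose coefficients are roots of unity. The points of $\gamma^*f^{n*}H$ have average height at most $2\hh_f(\gamma(C))+O(d^{-n})$. Averaged over $H$, they equidistribute to the nonatomic measure $\gamma^*T/D$ as $n\to\infty$. So $T\wedge S=\mu$ follows from the equidistribution of generic small points.
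\end{proof}

Let $\cG$ be the set of irreducible germs of analytic curves in $\bP^N$. Normalization makes $\cG$ a Riemann surface, whose connected components we call \emph{leaves}. The map $f$ acts on $\cG$, and sends each leaf onto a leaf by a finite branched covering. To take limits of measures, we give the set of smooth germs the topology of convergence of all jets. Let $\sigma_\gamma$ be the image of $\gamma^*\omega/D$ in $\cG$.

\begin{lemma}\label{tight}
The measures $\sigma_\gamma$ are tight. If $\sigma=\E\sigma_\gamma$, then the measure $\sigma(dy)\,\omega(dz)$ on pairs of points of a common leaf is symmetric.
\end{lemma}

\begin{proof}
Let $\pi:\bP^N\dashrightarrow\bP^1$ be a linear projection and $\omega_\pi$ the pullback of the spherical form. By Riemann--Hurwitz, $\pi\gamma$ has total ramification at most $4D$. Call $x\in C$ \emph{$\rho$-good} if the branch of $(\pi\gamma)^{-1}$ through $x$ is defined on the disc of radius $\rho$ about $\pi\gamma(x)$, and its image has $\gamma^*\omega$-area at most $1/2$. The other points have $\gamma^*\omega_\pi$-measure $O(\rho^2D)$. Indeed, the first condition fails only within distance $\rho$ of a ramification point, and the second is controlled by Fubini's theorem and Markov's inequality. Holomorphic discs of area at most $1/2$ form a normal family. On the set where $|x_j|$ is the largest coordinate, $\omega$ is comparable to $\sum_i\omega_{x_i/x_j}$. Tightness follows.

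The average of $\omega_\pi$ under the unitary group is $\omega$, and $\int\gamma^*\omega_\pi\le D$. Hence, for almost every $\pi$, no mass is lost: the images of $\gamma^*\omega_\pi/D$ have mean $\sigma_\pi=(\omega_\pi/\omega)\sigma$. Fix such a $\pi$ which is nonconstant on almost every germ. The geodesic flow of $\bP^1$ lifts to a flow on unit vectors over $C$, which preserves the product of $\gamma^*\omega_\pi$ with the angular measure. A trajectory of given length is covered by $O(1/\rho)$ overlapping discs of radius $\rho$, and all their centers are good with probability $1-O(\rho)$. On this event analytic continuation passes to the limit. So the lifted geodesic flow $\Phi_s$ on $\cG$ is defined almost everywhere and preserves the product of $\sigma_\pi$ with the angular measure. This is the asserted symmetry for pairs joined by a geodesic. Chains of geodesics give the general case.
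\end{proof}

Thus $\sigma$ comes from a transverse invariant measure \cite{Co}. For a Borel family $\beta$ of positive measures on the leaves, put
$$\av\beta=\iint k(y,z)\,\beta(dz)\,\sigma(dy),$$
where $k\ge0$ is any Borel kernel on the leaves with $\int k(y,z)\,\omega(dy)=1$. This number is independent of $k$, and does not change when mass is moved within leaves. It obeys Fatou's lemma for weak convergence on leaves. For a smooth form $\beta$ on $\bP^N$ it equals $\int\beta\wedge S$. If $E$ meets each leaf in a countable set, we write $\#E$ for $\av{\text{counting measure on }E}$. The invariance of $\E$ gives
\begin{equation}\label{forward}
\av{f^*\beta}=d\,\av\beta ,
\end{equation}
first when $\beta$ has a continuous density, and then in general by spreading $\beta$ over small discs. Let $u$ be a bounded $T$-psh function, $v$ a linear combination of such functions, and $\chi\ge0$ a function on $\bP^N$. Decreasing smooth approximation and Fatou's lemma give
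\begin{equation}\label{fatou}
\av{\chi T_u}\le\int\chi\,T_u\wedge S,\qquad \av{dv\wedge d^cv}\le\int dv\wedge d^cv\wedge S .
\end{equation}

\begin{lemma}\label{nu}
The formula $\nu(E)=\av{1_ET}$ defines an $f$-invariant probability measure on $\cG$ which projects to $\mu$. If $A$ is a union of leaves, then $\nu(A)=\sigma(A)$.
\end{lemma}

\begin{proof}
By \eqref{forward}, \eqref{fatou} and Lemma~\ref{generic}, it suffices to show that $\nu(A)\ge\sigma(A)$. Let $E_\rho$ be the set of germs through which $\pi$ has no inverse branch on the disc of radius $2\rho$. We saw that $\sigma_\pi(E_\rho)=O(\rho^2)$. The function $G\circ\Phi_\rho-G$ has integral zero over $A$. For each $\eta>0$ its modulus is at most
$$\eta+C_\eta\,\rho\int_0^\rho(\omega/\omega_\pi)\circ\Phi_s\,ds .$$
Since $\omega/\omega_\pi$ is $\sigma_\pi$-integrable, $E_\rho$ contributes $o(\rho^2)$ to the integral. Off $E_\rho$, Jensen's formula expresses the mean over all directions as the integral of $T-\omega$ against the Green function of a disc of radius $\rho$. Divide by the $\omega_\pi$-integral of this Green function, which is comparable to $\rho^2$, and use symmetry. We get
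$$\av{1_Ah_\rho T}=\av{1_Ah_\rho\,\omega}+o(1),$$
where $0\le h_\rho\le1$ and $h_\rho\to1$ wherever $\pi$ is locally invertible. Let $\rho\to0$.
\end{proof}

\begin{lemma}\label{dense}
Almost every leaf is Zariski dense in $\bP^N$.
\end{lemma}

\begin{proof}
Suppose not. Let $B$ be an irreducible $\Qbar$-subvariety of a Chow variety of proper cycles which contains the closures of a set of leaves of positive measure, and has least dimension. Let $k$ be the dimension of its members. Arguing as in Lemma~\ref{generic} with the measure $\nu$, we may assume that $Z\mapsto f^r(Z)$ maps $B$ dominantly to itself for some $r$. By comparing degrees, this map is $Z\mapsto d^{-rk}f^r_*Z$. It is therefore a morphism $f_B$, after we normalize $B$. The Chow line bundle is the Deligne pairing of $k+1$ copies of $\mathcal O(1)$, so $f_B^*$ multiplies it by $d^r$, up to torsion. Hence $f^r\times f_B$ is a polarized endomorphism of the universal family $\Gamma\subset\bP^N\times B$, of topological degree $d^{r\dim\Gamma}$.

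The family $\Gamma$ dominates $\bP^N$, because $\mu$ charges no proper subvariety. A general point $(x,Z)$ of $\Gamma$ has at most one preimage above each point of $f^{-r}(x)$, since $f^{-r}(Z)$ is smooth there. So $\dim\Gamma=N$ and $\dim B=N-k$, and the maps of fibers $\Gamma_x\to\Gamma_{f^r(x)}$ are bijective for general $x$. As $f^r$ is flat, the pullback of $\Gamma$ by $f^r$ is then irreducible, and these maps are surjective for all $x$. They are also finite. Thus $\{x:\dim\Gamma_x>0\}$ is totally invariant under $f^r$, and must be empty. So $f$ is fibered, a contradiction.
\end{proof}

\begin{lemma}\label{unram}
Almost every leaf is isomorphic to $\C$ or $\C^*$, and $f$ is unramified on it.
\end{lemma}

\begin{proof}
For $y$ on a hyperbolic leaf, let $p_y$ be the universal covering by the unit disc with $p_y(0)=y$, and put $\theta(y)=\int\log^+(1/|2\zeta|)\,p_y^*T$. This is finite, and it is positive $\nu$-almost everywhere. Preimages of hyperbolic leaves are hyperbolic, so these leaves form an invariant set modulo $\nu$. Since $f^*T=dT$, Littlewood's subordination principle gives $\theta\circ f\ge d\,\theta$. By Poincar\'e recurrence, the hyperbolic leaves have measure zero. By Lemma~\ref{dense}, almost every leaf is thus $\C$ or $\C^*$, and has infinite area.

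The restriction of $f$ to such a leaf has finite degree, hence finitely many ramification points. Let $A$ be the union of the leaves on which there is at least one, and let $\beta$ be the uniform probability measure on these points. Moving all the area to them gives $\sigma(A)=\infty\cdot\av\beta$. Hence $\sigma(A)=0$.
\end{proof}

Let $\Pi$ be the bundle of tangent lines of $\bP^N$, with a fixed projective embedding. Every leaf lifts holomorphically to $\Pi$. So does every $\gamma$, and its lift has degree $O(D)$ because $g(C)\le D$.

Let $F$ be a form of degree $m$ on $\Pi$. On the leaves where it does not vanish identically,
\begin{equation}\label{fmt}
\av{[F=0]}=O(m),\quad\text{and}\quad\av{[F=0]}\le m\ \text{ if $F$ is a form on $\bP^N$}.
\end{equation}
To see this, put $\psi=F/F'$ with $F'$ general. For each area form $\alpha$ of mass one on $\bP^1$, lower semicontinuity gives $\av{\psi^*\alpha}\le\E\deg(\psi\circ\gamma)/D$. Now let $\alpha$ tend to the Dirac mass at $0$.

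\begin{lemma}\label{count}
Let $X$ be $\bP^N$ or an irreducible subvariety of $\Pi$, of dimension $n\ge2$. Consider a Borel set of leaves in $X$, of which each proper subvariety of $X$ contains only a null set. Let $\Sigma_j\subset X$ be defined by equations of degree $O(d^j)$. Let $E_j$ be the set of points of these leaves that lie on $\Sigma_j$ but on no component of codimension at most one. Then $\#E_j=o(d^j)$.
\end{lemma}

\begin{proof}
Taking two general combinations of the equations, we see that $E_j$ lies over a set of pure codimension two and degree $O(d^{2j})$. Let $B_j$ be its image under a fixed finite linear projection $X\to\bP^n$. Vanishing to order $k$ along $B_j$ imposes $O(k^2d^{2j}m^{n-2})$ conditions on forms of degree $m$, since it suffices that the derivatives of order less than $k$ in two general directions vanish on $B_j$.

Suppose that $\#E_j\ge\epsilon d^j$ for all $j$ in a set $J$ with $q$ elements. There is $c_0>0$, independent of $J$, such that for large $m$ some nonzero form of degree $m$ vanishes to order at least $k_j=c_0\,m\,q^{-1/2}d^{-j}$ along $B_j$ for all $j\in J$. The largest of any set of the $k_j$ is at least half their sum. So the number of zeros of this form on our leaves is at least
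$$\tfrac12\sum_{j\in J}k_j\,\#E_j\ \ge\ \tfrac12\,c_0\,\epsilon\,m\sqrt q .$$
By \eqref{fmt}, $q$ is bounded.
\end{proof}

\begin{lemma}\label{bezout}
Almost every leaf avoids a given algebraic set of codimension two in $\bP^N$. If $V$ is a hypersurface and $A$ is an invariant union of leaves, then $\av{1_A[V]}=\nu(A)\deg V$.
\end{lemma}

\begin{proof}
Let $E$ be the set of points of leaves over the given algebraic set. By \eqref{forward} and Lemma~\ref{unram}, $\#f^{-j}(E)=d^j\#E$. So $\#E=0$ by Lemma~\ref{count}.

Write $[V]=(\deg V)T_w$ with $w\le0$, and put $w_j=d^{-j}w\circ f^j$. Then $\int w_j\,d\mu\to0$, so $w_j\to0$ in $L^1$ by (P3). We claim that $w_j\to0$ in $\sigma$-measure. Otherwise, some convex combinations of the $\max(w_j,-1)$ converge $\sigma$-almost everywhere to a nonzero function, while tending to $0$ in $L^1$. Their upper limit is $0$ outside the polar set of a quasi-psh function. A leaf meeting that set in positive area lies in it, and such leaves form a null set by Lemma~\ref{nu}. This proves the claim.

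Along a subsequence, then, $T_{w_j}\to T$ on almost every leaf. Fatou's lemma and \eqref{forward} give $\av{1_A[V]}\ge\nu(A)\deg V$. The same holds for the complement of $A$, and \eqref{fmt} forces equality.
\end{proof}

\section{Domination by the Green current}\label{dom}

So far the smallness of our curves has been used only through equidistribution. The next lemma extracts more from it.

\begin{lemma}\label{key}
If $P\le0$ is continuous and $T$-psh, then
$$\int(-P)\,T_P\wedge S\ \le\ 2\int(-P)\,T_P^N .$$
\end{lemma}

\begin{proof}
Rescale heights so that the place $K\subset\C$ has weight one. Put $\delta=\max(-P)$ and $I=\int(-P)T_P^N$. Let $\overline M$ be obtained from $\overline L$ by multiplying the metric at this place by $e^{-P-\delta}$. It is nef. Its essential minimum is at most $\delta$, since preperiodic points are Zariski dense. The integrals $\int(-P)T_P^i\wedge T^{N-i}$ increase with $i$, so
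$$\overline M^{N+1}=(N+1)\delta+\sum_{i=0}^N\int P\,T_P^i\wedge T^{N-i}\ge(N+1)(\delta-I).$$
By \eqref{bc}, $\int_0^e\vol(V^t_\bullet)\,dt\ge\delta-I$.

Fix $t<e$, and take $m$ so large that $V^t_m$ defines a map that is birational onto its image. Removing the fixed divisor leaves a linear system of degree $m'\le m$ whose base locus has codimension at least two. Its moving self-intersection is at most $m'm^{N-1}$. Let $\alpha$ be the pullback of the Fubini--Study form by this system. Lemma~\ref{bezout} and Crofton's formula give $\av\alpha=m'$, whence $\E\,D^{-1}\int\gamma^*\alpha\ge m'$. By Lemma~\ref{generic}, with probability one the system is birational on the $K$-curve $Z_\gamma$ formed by the conjugates of $\gamma(C)$. Letting $m\to\infty$, we get
$$\E\,\frac{\vol(V^t_\bullet|_{Z_\gamma})}{\deg Z_\gamma}\ge\vol(V^t_\bullet).$$
Restriction does not increase norms, and these volumes are monotone in $t$. So \eqref{bc} on $Z_\gamma$ gives $\E(\overline M^2\cdot Z_\gamma)/\deg Z_\gamma\ge2(\delta-I)$. Since $\hh_f(\gamma(C))\to0$, the left side equals $2\delta+\int P\,(T+T_P)\wedge S$. The lemma follows.
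\end{proof}

\begin{prop}\label{domination}
There is a constant $C_0$ with $S\le C_0T^{N-1}$.
\end{prop}

\begin{proof}
Let $\omega'$ be the Fubini--Study form of any Hermitian norm on $\C^{N+1}$, and write $T=\omega'+dd^cG'$. Let $u$ be smooth, with $-1\le u\le0$. We will show that
\begin{equation}\label{goal}
\int_{\{u<-3/4\}}\omega'\wedge S\le C_0\int_{\{u<0\}}\omega'\wedge T^{N-1},
\end{equation}
where $C_0$ depends only on $N$. This gives $\omega'\wedge S\le C_0\,\omega'\wedge T^{N-1}$. That suffices, since every positive form at a point is the value of some $\omega'$.

Let $s$ be a uniformly random linear form of norm one, let $R$ be large, and put
$$\delta=R^{-2},\qquad \ell=R^{-1}\log\|s\|,\qquad v=\max(u,\ell+\tfrac12).$$
Let $P$ be the largest $T$-psh function below $\delta\min(v,0)$; it is continuous. Choose $A$, independent of $R$ and $s$, with $\Theta=A\omega'+dd^cv\ge0$. The measure $T_P^N$ is carried by the contact set. On the part of that set where $v<0$, it is at most $(T+\delta\Theta)^N$. Write $v^-=\max(-v,0)$. Expanding and integrating by parts, we find
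\begin{multline*}
\int(-P)T_P^N\le\delta\int v^-d\mu+NA\delta^2\int v^-\omega'\wedge T^{N-1}\\
+N\delta^2\int_{\{v<0\}}dv\wedge d^cv\wedge T^{N-1}+O(\delta^3).
\end{multline*}
Now average over $s$. At each point, $\ell<-1/2$ has probability $O(e^{-R})$. So the first two terms, and the part of the third where $v=u$, are exponentially small. The rest of the third term lies in $\{u<0\}\cap\{-3/2\le\ell<-1/2\}$. Integration in polar coordinates shows that the mean of $1_{\{-3/2\le\ell<-1/2\}}\,d\ell\wedge d^c\ell$ is at most $C_1\omega'/R$, with $C_1$ depending only on $N$. So the mean of $\int(-P)T_P^N$ is at most
\begin{equation}\label{upper}
\frac{\delta^2}{R}\Bigl(NC_1\int_{\{u<0\}}\omega'\wedge T^{N-1}+o(1)\Bigr).
\end{equation}

For a lower bound, put $Q=\frac{\delta}{10}\bigl(\max(\ell,-2)-G'/R-3\bigr)$. For large $R$ we have $-3\delta/4<Q<-\delta/4$, and
$$T_Q\ge\frac{\delta}{10R}\,\Theta_s,\qquad\Theta_s=\omega'+dd^c\max(\log\|s\|,-2R)\ge0 .$$
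The current $\Theta_s$ is supported in $\{\ell\le-2\}$, and its mean is $\omega'$ by unitary invariance. On $\{\ell\le-2\}\cap\{u<-3/4\}$ we have $P<Q$. The comparison principle gives
$$\frac{\delta}{10R}\int_{\{u<-3/4\}}\Theta_s\wedge S\le\int_{\{P<Q\}}T_P\wedge S\le\frac4\delta\int(-P)\,T_P\wedge S .$$
Average over $s$, apply Lemma~\ref{key} and \eqref{upper}, and let $R\to\infty$. This proves \eqref{goal}.
\end{proof}

A positive current of bidimension $(1,1)$ has a density with respect to its trace measure, which is a semipositive Hermitian tensor. Its \emph{range} is a subspace of the tangent space. The next lemma is in the spirit of Dujardin's work on Fatou directions \cite{Du12}.

\begin{lemma}\label{rank}
If $\mu(Z)=0$, then the range of $T^{N-1}$ is a line at $(\omega\wedge T^{N-1})$-almost every point of $Z$.
\end{lemma}

\begin{proof}
We may assume that $Z$ is compact. As $\omega_j\wedge T^{N-1}\to\mu$, its mass on $Z$ tends to $0$. So along a subsequence $\omega_j\to0$ on the range of $T^{N-1}$, almost everywhere on $Z$.

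Let $H$ be a hyperplane and $n=N-1$. Let $A_j$ be the differential of $f^j|_H$, and put
$$u_j=\log^+\bigl(d^{j/2}\,\|\Lambda^{n-1}A_j\|/\|\Lambda^nA_j\|\bigr).$$
Then $\omega_j\ge e^{-2u_j}\omega$ on $TH$. Also $e^{2u_j}\omega_j^n\le\omega_j^n+n\,\omega\wedge\omega_j^{n-1}$ on $H$, so $\int_Hu_j\omega_j^n=O(1)$. Both $\log\|\Lambda^{n-1}A_j\|$ and $\log\|\Lambda^nA_j\|$ have $dd^c\ge-C(\omega+f^{j*}\omega)$. Hence $dd^cu_j$ is a difference of positive closed currents of mass $O(d^j)$. Since $T-\omega_j$ has a potential of size $O(d^{-j})$, integration by parts gives $\int_Hu_jT^n=O(1)$.

By Fatou's lemma, at $([H]\wedge T^{N-1})$-almost every point, $\omega_j$ does not tend to $0$ along our subsequence on any nonzero vector of $TH$. As $\omega$ is the average of the $[H]$, the range meets some hyperplane trivially at almost every point of $Z$.
\end{proof}

\section{Invariance under inverse branches}\label{inv}

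For a local inverse branch $\varphi$ of $f^j$, put $S_\varphi=d^{j(N-1)}\varphi^*S$. Proposition~\ref{domination} gives
\begin{equation}\label{domb}
S_\varphi\le C_0T^{N-1},
\end{equation}
with the same constant for all branches. By \eqref{forward}, $S_\varphi$ is the average of the $d^N$ currents attached to the extensions of $\varphi$ by one more step. So the densities of the $S_\varphi$ with respect to $\omega\wedge T^{N-1}$ form a bounded martingale along a uniformly random backward orbit. We will show that this martingale is constant.

\begin{lemma}\label{sing}
If $u$ is bounded and $T$-psh and $\varphi$ is a local inverse branch of $f$, then $T_u\wedge(S_\varphi-S)$ is singular with respect to $\mu$.
\end{lemma}

\begin{proof}
Put $\Xi=S-d^{1-N}f^*S$ off the critical set. Replacing $u$ by $d^{-1}u\circ f$, it suffices to show that $T_u\wedge\Xi$ is singular. Write it as $\rho\mu+\mu_s$ with $\mu_s$ singular. Fix $\epsilon>0$, take $U$ and the inverse branches $\varphi$ of $f^j$ from (P1), and let $j\to\infty$. The sets $\varphi(2U)$ are disjoint, have equal $\mu$-measure, and shrink. Hence all but $o(d^{Nj})$ of these branches have the following properties on $2U$.
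\begin{enumerate}
\item $\rho\circ\varphi$ is within $o(1)$ of a constant $\rho_\varphi$ in $L^1(\mu)$. (Approximate $\rho$ by continuous functions.)
\item $d^{Nj}\varphi^*\mu_s$ has mass $o(1)$. (Most of $\mu_s$ lies on a compact $\mu$-null set, which meets $o(d^{Nj})$ of the sets $\varphi(2U)$.)
\item $\Xi_\varphi=d^{j(N-1)}\varphi^*\Xi=S_\varphi-S_{f\circ\varphi}$ has mass $o(1)$. (The martingale converges.)
\end{enumerate}
Put $\Theta_\varphi=d^j\varphi^*T_u$. The sum of the masses of these currents is at most $d^j\int T_u\wedge f^{j*}\omega^{N-1}=d^{Nj}$. After discarding $\epsilon d^{Nj}$ more branches, each has mass at most $1/\epsilon$. So they have psh potentials $u_\varphi$ which are bounded in $L^1_{\rm loc}(2U)$. Let $\chi\ge0$ be a test function on $2U$ which is positive on $U$. By (1) and (2),
$$\rho_\varphi\int\chi\,d\mu+o(1)=\int\chi\,\Theta_\varphi\wedge\Xi_\varphi=\int u_\varphi\,dd^c\chi\wedge\Xi_\varphi .$$
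The right side is $o(1)$ by (3), \eqref{domb}, (P2) and the Cauchy--Schwarz inequality. Thus, for each $\eta>0$, we have $|\rho|<\eta$ on a proportion at least $1-2\epsilon-o(1)$ of $f^{-j}(U)$. By mixing, $\mu\{|\rho|<\eta\}\ge1-2\epsilon$. Hence $\rho=0$.
\end{proof}

Write $\cE(v,w)=\int dv\wedge d^cw\wedge T^{N-1}$ and $\cE(v)=\cE(v,v)$.

\begin{lemma}\label{ma}
Let $\psi$ be smooth. There are positive multiples $v_n$ of bounded $T$-psh functions such that $\sup|v_n|$ and $\cE(v_n)$ are bounded, $v_n\to\psi$ in $L^2(\mu)$, and
\begin{enumerate}
\item $\av{1_Z\,|dd^cv_n|}=O(1/n)$ for every $\mu$-null set $Z$;
\item $dd^cv_n\wedge(S_\varphi-S)$ has mass $O(1/n)$ for every local inverse branch $\varphi$ of $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t=n^{-3}$. By (P4), solve $T_u^N=e^z\mu$ with $z=n(u-t\psi)$, and put $v_n=u/t$. Then $|v_n|\le\sup|\psi|$ and $z=O(nt)$. Since $\int e^zd\mu=1$, we have $\int e^{z/N}d\mu=1-O(n^2t^2)$. Hence the positive measure
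\begin{equation}\label{defect}
T_u\wedge T^{N-1}-e^{z/N}\mu\quad\text{has mass }O(n^2t^2)=O(t/n).
\end{equation}
So $dd^cv_n\wedge T^{N-1}$ differs from $\frac nN(v_n-\psi)\mu$ by a measure of mass $O(1/n)$. Integrating against $v_n-\psi$ gives
$$\cE(v_n,v_n-\psi)+\frac nN\int(v_n-\psi)^2d\mu=O(1/n).$$
Thus $\cE(v_n)$ is bounded and $v_n\to\psi$ in $L^2(\mu)$. By \eqref{domb} and \eqref{defect}, the $\mu$-singular parts of $T_u\wedge S$ and $T_u\wedge S_\varphi$ have mass $O(t/n)$. Since $T\wedge S=T\wedge S_\varphi=\mu$, (1) follows from \eqref{fatou} and (2) from Lemma~\ref{sing}.
\end{proof}

Let $\psi$ run through a countable set of smooth functions which is dense in $C^0(\bP^N)$. By Mazur's lemma, there are convex combinations $w_i$ of the $v_n$ with $n\ge2^i$ whose increments are summable both in $\cE^{1/2}$ and in $L^2(\sigma)$, and which tend to $\psi$ $\mu$-almost everywhere. Put
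$$\widehat\psi=\limsup w_i,\qquad\Omega=\bigcup_\psi\{\widehat\psi\ne\psi\}\subset\bP^N .$$
Then $\mu(\Omega)=0$.

\begin{lemma}\label{unique}
Outside a $\sigma$-null set, a germ centered in $\Omega$ is determined by its center.
\end{lemma}

\begin{proof}
We use classical potential theory on the leaves \cite[Chapters 2 and 4]{FOT}. By \eqref{fatou} and Proposition~\ref{domination}, on almost every leaf $w_i\to\widehat\psi$ in $W^{1,2}_{\rm loc}$ and quasi-everywhere. So $\widehat\psi$ is quasi-continuous there, and $\Omega$ is quasi-open. By Lemma~\ref{ma}(1), the mass of $dd^cw_i$ on $\Omega$ tends locally to $0$. Hence $\widehat\psi$ is Dirichlet-orthogonal to every bounded, compactly supported $W^{1,2}$ function that vanishes quasi-everywhere off $\Omega$.

The leaf is parabolic, and the complement of $\Omega$ in it is not polar, since it carries $T$. So Brownian motion leaves $\Omega$ almost surely. As $\widehat\psi$ is bounded, for quasi-every point $y$ of the leaf in $\Omega$ we get
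$$\widehat\psi(y)=\int\psi\,dH_y,$$
where $H_y$ is the exit distribution from $\Omega$, regarded as a measure on $\bP^N$. The left side depends only on the center of $y$, so $H_y$ does too. But $H_y$ has no atoms and is carried by the image of the leaf. Two distinct leaves meet in a countable set, and a leaf has countably many self-intersections. The lemma follows.
\end{proof}

\begin{prop}\label{current}
$S_\varphi=S$ for every local inverse branch $\varphi$ of $f$.
\end{prop}

\begin{proof}
The formula $\av\beta'=d^{1-N}\av{f_*\beta}$ defines a second transverse invariant measure. By \eqref{forward}, $\av\beta\le\av{f^*f_*\beta}=d^N\av\beta'$. So $\av\beta=\av{q\beta}'$ for a function $0\le q\le d^N$ which is constant on leaves. Put $q_j=\prod_{i<j}q\circ f^i$. For a branch $\varphi$ of $f^{-j}$, the current $S_\varphi$ is obtained from $\sigma$ by giving the germ $y$ the weight $q_j(\varphi(y))$. Put
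$$\Lambda(y)=\sup\{q_j(y')\mid j\ge0,\ f^j(y')=y\},\qquad A=\{\Lambda<\infty\}.$$
The function $\Lambda\ge1$ is constant on leaves. By \eqref{domb} and Lemma~\ref{unique}, $A$ contains almost every germ centered in $\Omega$.

We have $\Lambda\circ f\ge q\Lambda$. So $A$ is invariant modulo $\nu$, and the ergodic theorem gives $\int_A\log q\,d\nu\le0$. On the other hand, with $\nu'(E)=\av{1_ET}'$,
$$\int_Aq^{-1}d\nu\le\nu'(f^{-1}A)=\nu(A).$$
Since $q^{-1}\ge1-\log q$, with equality only at $q=1$, these inequalities force $q=1$ $\nu'$-almost everywhere on $f^{-1}A$. Therefore, for a branch $\varphi$ of $f^{-1}$, the current $S_\varphi-S$ has no mass on $\Omega$. For a test function $\chi$ on the domain of $\varphi$, Lemma~\ref{ma}(2) now gives
$$\int\psi\,dd^c\chi\wedge(S_\varphi-S)=\lim_i\int w_i\,dd^c\chi\wedge(S_\varphi-S)=0 .$$
By density, this holds for all smooth $\psi$. So $dd^c\psi\wedge(S_\varphi-S)=0$ for all $\psi$, and $S_\varphi=S$.
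\end{proof}

We need the same statement for the whole distribution of tangent directions. A Borel function $h\ge0$ on the tangent bundle with $h(a\xi)=|a|^2h(\xi)$ defines a density on each leaf. Put $\vv(h)=\av h$. We regard $\vv$ as a measure on $\Pi$. For an inverse branch $\varphi$ of $f$ on $U$, put $\vv_\varphi(h)=d^{N-1}\vv(1_{\varphi(U)}\,h\circ Df)$. By \eqref{forward}, $\vv$ is the average of the $\vv_\varphi$.

\begin{prop}\label{varifold}
$\vv_\varphi=\vv$ over $U$ for every $\varphi$.
\end{prop}

\begin{proof}
Over a $\mu$-null set, all these measures are carried by the line field of Lemma~\ref{rank}. They are therefore determined there by their currents, and Proposition~\ref{current} applies.

Write the remaining part of $\vv$ as $\int\vv_y\,d\mu(y)$, and let $M_y$ be the Hermitian tensor of second moments of $\vv_y$. It defines a Hermitian norm on its range. Using unit vectors for this norm, regard $\vv_y$ as a measure $\kappa_y$ on the projectivized range; its mass is the rank of $M_y$. By Proposition~\ref{current}, $d^{-1/2}Df$ carries $M_{\varphi(y)}$ to $M_y$, so it is an isometry between the ranges. Thus $\kappa_y$ is the average of isometric images of the $\kappa_{\varphi(y)}$. The bounded quantity
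$$e(y)=\iint\exp\bigl(|(\xi,\xi')|^2\bigr)\,d\kappa_y(\xi)\,d\kappa_y(\xi')$$
is a strictly convex function of $\kappa_y$. So $e(y)$ is at most the average of the $e(\varphi(y))$. The two sides have the same integral, because $f^*\mu=d^N\mu$. Hence all the isometric images equal $\kappa_y$, for almost every $y$.
\end{proof}

\section{Proof of the main theorem}\label{proof}

\begin{proof}[Proof of Theorem~\ref{main}.]
We keep the assumptions of Section~\ref{leaves} and show that $f$ is Latt\`es. Take an irreducible subvariety of $\Pi$, of least dimension $n$, which contains the lifts of a set of leaves of positive measure. It dominates $\bP^N$ by Lemma~\ref{dense}. As in Lemma~\ref{generic}, we may take it periodic under the rational map induced by $Df$. Let $\cX$ be the union of its cycle, and let $\cA$ be the union of the leaves that lift into $\cX$. Then $\cA$ is invariant modulo $\nu$. So Proposition~\ref{varifold} holds for the part of $\vv$ coming from $\cA$, which is the restriction of $\vv$ to $\cX$. Lemma~\ref{count} applies to each component of $\cX$. From now on we consider only leaves in $\cA$.

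Suppose first that $n>N$. We claim that $Df$ kills the tangent line at no point of almost any leaf. Let $E$ be the set of points where it does. Then $f^{-j}(E)$ lies over
$$\Sigma_j=\{\tau\in\cX\mid Df^{j+1}(\tau)=0\},$$
which is defined by equations of degree $O(d^j)$. Outside a set of codimension two in $\bP^N$, which almost all leaves avoid, the kernel of $Df^{j+1}$ has dimension at most one. There $\Sigma_j$ has dimension at most $N-1\le n-2$. Lemma~\ref{count} gives $d^j\#E=o(d^j)$, which proves the claim.

A \emph{crossing} of a prime divisor $V$ is a point of a leaf lying over $V$. Its \emph{order} $k$ is the order of vanishing of a local equation of $V$ on the leaf. Define its \emph{index} to be $k$ if $n=N$, and $k/a$ if $n>N$, where $a$ is the multiplicity of the germ. Let $c_V$ be the distribution of the index, each crossing being weighted by its order. By Lemma~\ref{bezout}, its mass is $\nu(\cA)\deg V>0$.

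Let $W$ be a prime divisor which $f$ maps onto $V$ with ramification index $e$ and degree $\delta$. By Lemma~\ref{unram} and the claim, $f$ sends almost every crossing of $W$ of index $\iota$ to a crossing of $V$ of index $e\iota$. We show that
\begin{equation}\label{law}
c_W(\iota)=\delta\,d^{1-N}c_V(e\iota)\quad\text{for all }\iota>0 .
\end{equation}
Let $\psi$ be a rational function with a simple zero along $V$. By Lemma~\ref{bezout}, $\av{1_\cA[\psi=t]}$ is independent of $t$. So, as $t\to0$, all but $o(1)$ of the points of $\{\psi=t\}$ on the leaves belong to the groups of $k$ points near zeros of $\psi$ of order $k$. The index of a crossing of $V$ can be read from the tangent lines $\tau$ at these points. If $n>N$, then $\log\|d\psi|_\tau\|/\log|t|\to1-1/\iota$. If $n=N$, a general point of $\cX$ determines its leaf, as an integral curve.

Take a neighborhood $U$ of a general point of $W$ on which $f$ has the form $(z_1^e,z_2,\dots,z_N)$. By Proposition~\ref{varifold}, for almost every $t$, the map $Df$ sends the distribution of tangent lines along $U\cap\{\psi\circ f=t\}$ to $e\,d^{1-N}$ times their distribution along $f(U)\cap\{\psi=t\}$. A crossing of $W$ of order $k$ accounts for $ek$ points of $\{\psi\circ f=t\}$. Let $t\to0$ and sum over the $\delta$ sheets of $W$ over $V$. This proves \eqref{law}.

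Next we show that only $o(d^j)$ crossings of $f^{-j}(V)$ have index different from $1$. Let $U_0\subset\bP^N$ be a dense Zariski open set over which each component of $\cX$ is flat with reduced fibers. The crossings outside $U_0$ number $O(1)$. Over $U_0$, a crossing of index different from $1$ is tangent to $f^{-j}(V)$; for $n=N$ this holds because the leaves are smooth there. Let $s_j$ be a reduced equation of $f^{-j}(V)$, and work on one component of $\cX$. The points of $\{s_j=0\}$ at which this component is not smooth over $U_0$ have codimension at least two, so Lemma~\ref{count} disposes of them.

Near any other point, $\{s_j=0\}$ is a smooth hypersurface of the component. Let $\xi$ be a local generator of the tautological line bundle. If $ds_j(\xi)$ vanished on this hypersurface, it would be divisible by $s_j$. Along the leaf we would then have $s_j'=b\,s_j$ with $b$ holomorphic, which is impossible at a zero of finite order. So $\{s_j=ds_j(\xi)=0\}$ has codimension two at our crossing, and Lemma~\ref{count} applies again.

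Let $W$ now run over the components of $f^{-j}(V)$, with ramification indices $e_W$ and degrees $\delta_W$ under $f^j$. The measure $\sum e_Wc_W$ has mass $d^j\nu(\cA)\deg V$, and it weights each crossing by the order of its image on $V$. By \eqref{forward}, the crossings of weight above $k_0$ make up a proportion of it which tends to $0$ as $k_0\to\infty$, uniformly in $j$. So the indices different from $1$ make up a proportion $o(1)$. By \eqref{law}, $c_V$ is therefore concentrated at a single positive integer $n(V)$, and
\begin{equation}\label{orb}
n(f(W))=e\,n(W)
\end{equation}
for every prime divisor $W$ with ramification index $e$ under $f$. Moreover, the components with $e_W\ne n(V)$ contribute $o(d^{Nj})$ to $\sum e_W\delta_W=d^{Nj}$.

The image under $f^j_*$ of the ramification divisor of $f^j$ has degree at most $(N+1)d^{Nj}$. Its coefficient along $V$ is
$$\sum_W(e_W-1)\delta_W=\bigl(1-1/n(V)+o(1)\bigr)d^{Nj}.$$
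So $\Delta=\sum_V(1-1/n(V))V$ is a finite sum. By \eqref{orb}, its support is forward invariant and contains the critical values, so $f$ is postcritically finite. Also by \eqref{orb}, the ramification divisor of $f$ is $f^*\Delta-\Delta$. In particular $\deg\Delta=N+1$. This is the analogue of a parabolic orbifold in the sense of Thurston \cite{DH}.

Choose $r$ and a rational $r$-canonical form $\eta$ with divisor $-r\Delta$. Then $f^*\eta$ is a constant multiple of $\eta$. The locus where $|\eta|^{2/r}$ is not locally integrable is Zariski closed and totally invariant, hence empty. Let $X\to\bP^N$ be the finite normal cover obtained by extracting an $r$-th root of $\eta$. Then $f$ lifts to a polarized endomorphism of $X$. The root is a square-integrable $N$-form, so it is holomorphic on a resolution of $X$, and $X$ is not uniruled. By Nakayama--Zhang and Greb--Kebekus--Peternell, a polarized endomorphism of a normal projective variety that is not uniruled lifts to a finite cover by an abelian variety; see \cite[Theorem 1.21]{GKP} and \cite[Lemma 4.3]{MZ}. Thus $f$ is Latt\`es.
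\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}.]
The map $f$ is not postcritically finite, so it is not Latt\`es. The hypothesis that $f$ is not fibered was used only in Lemma~\ref{dense}. So it suffices to rule out the family $\Gamma$ constructed there. Its normalization $X$ has a nonconstant morphism to a variety of smaller dimension, so $X\ne\bP^N$. Hence $X\to\bP^N$ is branched along a nonzero divisor.

We saw that $X$ is the normalization of its own pullback by $f^r$. So $f^r$ maps branch components to branch components, and every noncritical preimage of a branch component is a branch component. Take a periodic branch component $V$. It has infinitely many iterated preimages, because $f$ is unexceptional. One of them must therefore be critical for $f^r$. Thus $f$ has a preperiodic critical component, a contradiction. For rational curves we may now take any $\epsilon<c$.

Finally, a general endomorphism is unexceptional (see \cite[\S1]{DS08}), is not postcritically finite \cite{GTV}, and has irreducible critical hypersurface by Bertini's theorem.
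\end{proof}

Our argument is by contradiction and gives no value for $c$. It also leaves out maps with a totally invariant subvariety, among them the polynomial maps of \cite{GT}; for these the limit curves can omit hypersurfaces, and Lemma~\ref{bezout} can fail. We expect that \eqref{ineq} persists for such maps once those with parabolic orbifolds are excluded and rational fibrations are counted as exceptions. We also expect an analogue for subvarieties of any dimension, with the sectional genus in place of $g(C)$. We have not proved either statement.

\end{document}
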